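\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{Theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aa}{\mathcal A}\newcommand{\Dd}{\mathcal D}
\newcommand{\Ff}{\mathcal F}\newcommand{\Gg}{\mathcal G}
\newcommand{\Ll}{\mathcal L}\newcommand{\Nn}{\mathcal N}
\newcommand{\bg}{\mathbf g}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\diag}{diag}

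\title[Mobility edges on graphs of polynomial growth]{Mobility edges for the Anderson model on regular graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $K\ge2$ we construct $(K+1)$-regular graphs of polynomial volume growth on which the Anderson model has the phase diagram of the Bethe lattice. At any disorder strength the spectrum is purely absolutely continuous throughout the delocalized phase of the tree, and pure point wherever the tree satisfies the fractional moment criterion. The growth exponent is an absolute constant. Together with a theorem of Aggarwal and Lopatto this gives sharp mobility edges on finite dimensional graphs of bounded degree, for instance for Gaussian and Cauchy potentials.
\end{abstract}

\maketitle

\section{Introduction and Results}

The aim of this paper is to prove a sharp Anderson transition in finite dimension. We work with the adjacency operator of a regular graph of polynomial growth and an independent identically distributed potential. The disorder may have any strength, and both phases of the Bethe lattice are carried over up to their boundaries.

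On $\ZZ^d$, $d\ge3$, localized and extended states are expected to be separated by sharp energies, the mobility edges. Localization at large disorder or extreme energies is classical, see \cite{AM}. A recent preprint \cite{O1} obtains an interval of purely absolutely continuous spectrum for weak uniform disorder, and \cite{O2} obtains pure point spectrum for $d=2$. These results do not reach the transition. More is known on the Bethe lattice, whose phase diagram was predicted in \cite{AAT}. Extended states at weak disorder were found in \cite{Kl,ASW,FHS}. Aizenman and Warzel \cite{AW} gave nearly complementary criteria for the two phases, and Aggarwal and Lopatto \cite{AL} proved that mobility edges exist for large degree. Liu and Lopatto \cite{LL} drew consequences for eigenvectors of finite random regular graphs. Trees and random regular graphs, however, are infinite dimensional.

Sadel \cite{Sa1,Sa2} proposed to approach the lattice through other graphs of polynomial growth. He proved absolutely continuous spectrum on antitrees and partial antitrees whose growth exponent exceeds two. These models are one-channel operators: consecutive shells are coupled by a matrix of rank one, which averages the potential over a shell. This requires unbounded degrees and edge weights tending to zero. Our graphs also consist of growing shells, but the degree is fixed and all weights equal one. The number of channels then grows polynomially, and the potential is not averaged out. To our knowledge, Theorem~\ref{th:edge} gives the first sharp mobility edge for the Anderson model on a graph of bounded degree and polynomial growth.

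Our graphs look like the Bethe lattice locally. This alone says little about the spectral type, because an extended wave runs through all the loops. We therefore follow the conductance from a far shell inwards and close the loops one edge at a time, with an infinite tree attached to every open half-edge. Three facts drive the proof. By conservation of current, closing an edge essentially does not increase the total deviation from the self-consistent law of the tree. Growing trees contracts this deviation at \emph{every} delocalized energy. Finally, the conductance lost by closing an edge is superlinear in the conductance per channel.

Several of the tools have a history. Comparison with attached trees is the cavity method of \cite{AAT}, used for random regular graphs in \cite{BHY}. Contraction estimates for the tree recursion at weak disorder appear in \cite{FHS}. Adding edges one by one is familiar from interpolation arguments such as \cite{BGT}. The recursion for the conductance is modeled on the scaling theory of disordered wires \cite{Be}; its relation to absolutely continuous spectrum in one dimension is treated in \cite{BJLP}. For transfer matrices with growing rank see \cite{Sa3}.

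\subsection{Layered regular graphs}

Fix integers $K\ge2$ and $d\ge1$ and let
$$
m_n=2n^d,\qquad h_n=\lceil(\log n)^{2/3}\rceil,\qquad q_n=K^{h_n}.
$$
Note that $q_n=n^{o(1)}$ and $q_n/\log n\to\infty$. Let $\TT$ be the rooted tree in which each vertex has $K$ children. Let $\TT_h$ consist of its first $h$ generations, the root $0$ being the first.

\begin{definition}
Take $m_{n+1}$ disjoint copies of $\TT_{h_n}$ and attach $K$ half-edges to each vertex of the last generation. A \emph{layer} of order $n$ is obtained by joining all but $m_n$ of these $m_{n+1}q_n$ half-edges in pairs. The unpaired half-edges are its \emph{ports}. A layer is \emph{good} if it is connected and has no cycle of length at most $h_n/2$, where loops and double edges count as cycles. The \emph{raw} layer is the random layer obtained by ordering the half-edges uniformly at random and joining consecutive pairs until $m_n$ are left.
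\end{definition}

\begin{prop}\label{prop:repair}
There is $n_0$ such that for $n\ge n_0$, with probability at least $1/2$, the raw layer can be made good by replacing at most $q_n$ of its pairs.
\end{prop}

\begin{definition}
Enlarge $n_0$ so that $h_{n_0}\ge4$. Independently for each $n\ge n_0$, condition the raw layer on the event in Proposition~\ref{prop:repair} and repair it by some fixed rule. Call the result $\GG_n$. Join the ports of $\GG_{n+1}$ to the roots of $\GG_n$ in some fixed order. Join the ports of $\GG_{n_0}$, two at a time, to the two vertices of degree $K$ in copies of the complete graph on $K+2$ vertices with one edge removed. This defines the random graph $\GG$.
\end{definition}

\begin{prop}\label{prop:geom}
Every realization of $\GG$ is simple, connected and $(K+1)$-regular. The ball of radius $r\ge1$ around a vertex $x$ has at most $C_x\,r^{d+2}$ vertices. For large $n$, every cycle meeting $\GG_n$ has length at least $h_n/3$.
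\end{prop}

\subsection{Spectral Theory}

On a graph with adjacency operator $\Aa$ we consider $H=\Aa+V$, where the $V_x$ are independent with density $\rho$, and independent of the graph.

\begin{assumption}
There is $C_\rho$ such that $\rho(v)\le C_\rho(1+v^2)^{-1}$ for all $v\in\RR$.
\end{assumption}

This covers the Gaussian, Cauchy and uniform distributions with any coupling constant. Let $G_\TT$ be the Green's function of $H$ on $\TT$. For almost every $E$ its boundary values exist almost surely, and $\Gamma=G_\TT(0,0;E+i0)$ satisfies
\begin{equation}\label{eq:rde}
\Gamma=(V-E-\Gamma_1-\dots-\Gamma_K)^{-1},
\end{equation}
where the $\Gamma_j$ are independent copies of $\Gamma$. We only consider such energies. Following \cite{AW}, put
$$
\varphi(s;E)=\limsup_{|x|\to\infty}\,|x|^{-1}\log\EE|G_\TT(0,x;E+i0)|^s,\qquad 0<s<1.
$$
The delocalized and the localized phase of the Bethe lattice are
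\begin{align*}
\Dd&=\{E:\ \im\Gamma>0\text{ almost surely}\},\\
\Ll&=\{E:\ \varphi(s;E)<-\log K\text{ for some }s\in(0,1)\}.
\end{align*}

\begin{Theo}\label{th:main}
There is an absolute constant $d_0$ such that the following holds for all $d\ge d_0$, all $K\ge2$ and every $\rho$ satisfying the Assumption. For almost every graph $\GG$ and almost every potential on it:
\begin{enumerate}[{\rm (i)}]
\item The spectrum of $H$ is purely absolutely continuous in $\Dd$. More precisely, the spectral measure of each $\delta_x$ is equivalent to Lebesgue measure on $\Dd$.
\item The spectrum of $H$ is pure point in $\Ll$.
\end{enumerate}
\end{Theo}

\begin{rem*}
\begin{enumerate}[{\rm (i)}]
\item The set $\Dd$ is the essential support of the absolutely continuous spectrum of the tree. Let $\varphi(1;E)=\lim_{s\uparrow1}\varphi(s;E)$. If $\rho$ is continuous, positive and has finitely many humps, then almost every $E$ with $\varphi(1;E)>-\log K$ lies in $\Dd$ \cite[Theorem~2.5]{AW}. Theorem~\ref{th:main} then settles the spectral type outside the critical set $\{\varphi(1;E)=-\log K\}$, on which we make no claim.
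\item It is essential that $d_0$ does not depend on the energy, since otherwise one could not reach the mobility edge. The value given by our proof is large. In analogy with \cite{Sa1} one expects $\sum_n m_n^{-1}<\infty$ to suffice, but we do not prove this. As for antitrees, the constant in the growth bound depends on the center of the ball.
\item The law of $\GG$ does not depend on $\rho$. Hence a single deterministic graph serves any given countable family of densities.
\end{enumerate}
\end{rem*}

\section{Application to mobility edges}

Let $\rho_0$ be the standard Gaussian or Cauchy density and let $g>1/(4\rho_0(0))$. Define $E_g>0$ by $\rho_0(E_g)=1/(4g)$.

\begin{Theo}\label{th:edge}
Let $d\ge d_0$ and let $K$ be sufficiently large, depending on $g$. There are energies $E_-<E_+$, tending to $-E_g$ and $E_g$ as $K\to\infty$, with the following property. For almost every $\GG$, the operator
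$$
-\frac{g}{K\log K}\,\Aa+V,\qquad V_x\text{ independent with density }\rho_0,
$$
almost surely has spectrum $\RR$, which is purely absolutely continuous in $(E_-,E_+)$ and pure point outside this interval.
\end{Theo}

\begin{proof}
The same statement on the tree is a special case of \cite[Theorem~1.3]{AL}. It is proved there by determining the sign of $\varphi(1;E)+\log K$ for the rescaled operator, which is positive between the two edges and negative outside; see \cite[Section~1.4]{AL}. (Taking $\im z\downarrow0$ after $|x|\to\infty$, as is done there, gives the same $\varphi$ for almost every $E$ \cite[Section~3]{AW}.) So after multiplying the operator by $-K\log K/g$, the inner interval lies in $\Dd$ and its complement in $\Ll$, up to Lebesgue null sets. By spectral averaging a fixed null set almost surely has no spectral weight. Now apply Theorem~\ref{th:main}.

By Proposition~\ref{prop:geom}, $\GG$ contains infinitely many disjoint copies of each ball of the Bethe lattice. On some of them the potential is as close as we like to any given constant. Weyl's criterion shows that the spectrum is $\RR$.
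\end{proof}

\begin{rem*}
The same proof applies to all densities in \cite[Theorem~1.3]{AL}, including those with more than two mobility edges. For every $K\ge2$ one can also use the Lyapunov exponent criterion \cite[Theorem~2.1]{AW}. For the Cauchy distribution of width $\lambda$ it shows that $\Aa+V$ on $\GG$ has purely absolutely continuous spectrum where $E^2/(K+1)^2+\lambda^2/(K-1)^2<1$.
\end{rem*}

\section{Proof of Propositions~\ref{prop:repair} and \ref{prop:geom}}

Write $h=h_n$, $q=q_n$ and $N=m_{n+1}q$. Call a pair of the raw layer \emph{short} if it closes a cycle of length at most $h/2$ at the moment it is formed. When $M$ half-edges are free, the next pair is short with probability at most $CK^{h/2}/M$. So the expected number of short pairs is at most $CK^{h/2}\log q=o(q)$.

Let $U$ be a set of $k\le m_{n+1}/2$ trees, and reveal the partners of its half-edges one at a time. This takes at least $kq/2$ steps. As long as at most $q/100$ pairs leaving $U$ have been found, at least $N/2-q/100$ half-edges outside $U$ are unrevealed, and at most $m_n\le N/q$ ports remain to be placed. So the next half-edge is paired outside $U$ with probability at least $1/3$. Hence at most $q/100$ pairs leave $U$ with probability at most $e^{-ckq}$, and $\sum_{k\ge1}m_{n+1}^ke^{-ckq}\to0$.

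With probability tending to one, removing the short pairs therefore leaves a connected graph without cycles of length at most $h/2$. A ball of radius $h$ carries at most $Cq<m_n$ half-edges. So we can restore the number of pairs by repeatedly joining two free half-edges at distance greater than $h$. This proves Proposition~\ref{prop:repair}.

For Proposition~\ref{prop:geom}, the first claim is clear and the second follows from $\#\GG_n\le m_{n+1}q_n\le Cn^{d+1}$. A cycle through $\GG_n$ of length less than $h_n/3$ stays in layers $\GG_k$ with $h_k\ge h_n-1$. It cannot lie in a single layer, as the layers are good. So it joins two roots within the innermost layer $\GG_k$ that it meets. This takes at least $2h_k$ vertices, a contradiction. \qed

\section{Basic Green's function identities}

Let $\HH$ be the open upper half plane and $\jb z=(1+|z|^2)^{1/2}$. The chordal distance $\chi(z,z')=|z-z'|/(\jb z\jb{z'})$ is invariant under $z\mapsto1/z$. We write $W$ for the Wasserstein $1$-distance with respect to $\chi$. The symbols $V,V',V_j$ denote independent variables with density $\rho$. For matrices, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms.

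Constants $C,c>0$ may depend on $K,d,\rho,E$. In contrast, $\kappa>0$ always denotes an \emph{absolute} constant, which we decrease finitely many times. The finite matrices that we invert are almost surely invertible, as their determinants are non-zero polynomials in the potential.

\subsection{A priori bounds}

For $0<s<1$ the Assumption gives
\begin{equation}\label{eq:dec}
c\jb\zeta^{-s}\le\EE|V-\zeta|^{-s}\le C\jb\zeta^{-s},\qquad \EE\jb{V-\zeta}^{-2}\le C\jb\zeta^{-2},\qquad\zeta\in\CC.
\end{equation}

\begin{lemma}\label{lem:apriori}
\begin{enumerate}[{\rm (i)}]
\item Let $G=(Y+V)^{-1}$, where $Y$ is a complex symmetric matrix with $\im Y\le0$. Averaging only over $V_x$ and $V_{x'}$, one has $\EE\im G(x,x)\le C$ and $\EE|G(x,x')|^s\le C_s$ for $0<s<1$.
\item Let $1\le k\le K$, $\Sigma_j\in\overline\HH$ and $y=E-V+\sum_{j=1}^k(V_j-E-\Sigma_j)^{-1}$. Then, uniformly in the $\Sigma_j$,
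$$
\EE\,\frac{\im y}{|\zeta+y|^2}\le C\jb\zeta^{-2},\qquad\zeta\in\overline\HH.
$$
\item For $E\in\Dd$ one has $\PP(|\Gamma|>1/\tau)\le C\tau$ and $\PP(\im\Gamma\le\tau)\le C\tau^{1/9}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is standard \cite{AM}. One has $G(x,x)=(V_x-\alpha)^{-1}$ with $\im\alpha\ge0$, which settles $x=x'$. Otherwise $G(x,x')=b/((V_x-\alpha)u-b^2)$ with $u=V_{x'}-\beta$. By \eqref{eq:dec}, the average of $|G(x,x')|^s$ over $V_x$ is at most $C|b|^s(|u|+|\alpha u+b^2|)^{-s}$. This is at most $C|u|^{-s}$ if $|b|\le1$, at most $C|u+b^2/\alpha|^{-s}$ if $|\alpha|\ge|b|>1$, and at most $C$ otherwise.

For (ii) we may assume $\Sigma_j\in\HH$ by Fatou's lemma. Let $P_z(t)=\pi^{-1}\im z/|z-t|^2$, so that $P_{z+z'}=P_z*P_{z'}$. For $\gamma=(V-E-\Sigma)^{-1}$ we have
$$
\EE P_\gamma(t)=\frac1\pi\,\EE\,\frac{\im\Sigma}{|1-t(V-E-\Sigma)|^2}\le\frac{\|\rho\|_\infty}{t^2}.
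$$
Probability densities bounded by a multiple of $t^{-2}$ are stable under convolution, and $\rho$ is bounded. Thus $\EE P_y(t)\le C\jb t^{-2}$, which is the claim for real $\zeta$. The function $|(\zeta+i)/(\zeta+y)|^2$ is bounded and subharmonic on $\HH$. So it is dominated by the Poisson integral of its boundary values, and the claim extends to all $\zeta$.

The first bound in (iii) follows from \eqref{eq:rde} and $\rho\le C$. Then \eqref{eq:rde} also gives $\PP(|\Gamma|\le\tau)\le C\tau$. Since $\im\Gamma=|\Gamma|^2\sum_j\im\Gamma_j$, the function $F(t)=\PP(\im\Gamma\le t)$ satisfies $F(t)\le C_1(t/u)^{1/2}+F(u)^2$ for all $t,u>0$, with $C_1\ge1$. Choose $t_0>0$ with $F(t_0)\le1/4$ and put $\epsilon_k=2^{-2^k-1}$, $t_{k+1}=t_k\epsilon_k^4/C_1^2$. By induction $F(t_k)\le\epsilon_k$. As $t_{k+1}\ge c\,\epsilon_k^9$, the claim follows.
\end{proof}

\subsection{Networks}

A \emph{network} is a finite graph, possibly with loops and multiple edges, with a real potential and a finite set of \emph{leads}. A lead $c$ has a vertex $x_c$ and a value $\Gamma_c\in\HH$. The Green's function and the scattering matrix are
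\begin{gather*}
G=\Big(\Aa+V-E-\sum_c\Gamma_c\,\delta_{x_c}\delta_{x_c}^*\Big)^{-1},\\
S_{cc'}=\delta_{cc'}+2i\sqrt{\im\Gamma_c\,\im\Gamma_{c'}}\;G(x_c,x_{c'}).
\end{gather*}
The matrix $S$ is symmetric. It is unitary because $\im G=\sum_c\im\Gamma_c\,G^*\delta_{x_c}\delta_{x_c}^*G$. For a lead $a$ define $\xi_a,\Sigma_a,\gamma_a,y_a$ by
\begin{gather*}
G(x_a,x_a)=(\xi_a-\Gamma_a)^{-1},\qquad \xi_a=V_{x_a}-E-\Sigma_a,\\
\gamma_a=1/\xi_a,\qquad y_a=E-V_{x_a}+\Gamma_a.
\end{gather*}
Then
$$
S_{aa}=s_{y_a}(\Sigma_a),\qquad\text{where}\quad s_y(\Sigma)=\frac{\Sigma+\bar y}{\Sigma+y}.
$$
Put $v_c=\sqrt{\im\Gamma_c}\,G(x_c,x_a)/G(x_a,x_a)$ for $c\ne a$. By the Schur complement formula, $\Sigma_a$ and $v$ do not depend on $V_{x_a}$ and $\Gamma_a$. The formula for $\im G$ gives $\|v\|^2=\im\Sigma_a$.

Replace $\Gamma_a$ by $\zeta\in\overline\HH$, and let $S^{a,\zeta}$ be the block of the scattering matrix on the leads other than $a$. It is a contraction, and it equals a $\zeta$-independent matrix plus $2i(\xi_a-\zeta)^{-1}vv^\top$. Hence
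\begin{equation}\label{eq:ward}
\|S^{a,\zeta}-S^{a,\zeta'}\|_1=\frac{2\im\Sigma_a\,|\zeta-\zeta'|}{|\xi_a-\zeta|\,|\xi_a-\zeta'|}.
\end{equation}
For $\zeta=(V'-E-\Sigma)^{-1}$, $\zeta'=(V'-E-\Sigma')^{-1}$ and $y'=E-V'+\gamma_a$, the right hand side equals
\begin{equation}\label{eq:cost}
\frac{2\im y'\,|\Sigma-\Sigma'|}{|\Sigma+y'|\,|\Sigma'+y'|}=|s_{y'}(\Sigma)-s_{y'}(\Sigma')|.
\end{equation}

The leads will be divided into \emph{far} and \emph{near} ones. Let $r$ be the block of $S$ on the far leads. For a near lead $a$ let $\psi_a=(S_{ca})_{c\text{ far}}$ and $J_a=\sum_{c\text{ far}}|v_c|^2\le\im\Sigma_a$. The \emph{conductance} is
\begin{equation}\label{eq:cond}
\Gg=\sum_{a\text{ near}}\|\psi_a\|^2=\#\{\text{far leads}\}-\|r\|_2^2,\qquad \|\psi_a\|^2=\frac{4J_a\im y_a}{|\Sigma_a+y_a|^2}.
\end{equation}

We will often use the following \emph{rank bound}. Suppose two networks have the same vertices and far leads, and their matrices $G^{-1}$ differ by rank $k$. The blocks of $S$ on their common leads are contractions which differ by rank at most $k$, hence by at most $2k$ in trace norm. So $\Gg$ changes by at most $4k$. The vectors $(S_{cc})_c$ and $(\|\psi_c\|^2)_c$, indexed by the common near leads, change by at most $4k$ in $\ell^1$.

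\section{Stability of the recursion on the tree}\label{sec:tree}

In this and the next section we fix $E\in\Dd$. Let $\mu$ be the law of $\Gamma$ and $\sigma_*$ the law of $\Gamma_1+\dots+\Gamma_K$. By $Z,Z_j$ we denote independent sums of $K-1$ independent copies of $\Gamma$. With $y=E-V+\Gamma$ put
$$
w(\Sigma)=\EE\,\frac{\im y}{|\Sigma+y|^2},\qquad\text{so that}\quad c\jb\Sigma^{-2}\le w(\Sigma)\le C\jb\Sigma^{-2}
$$
by Lemma~\ref{lem:apriori}(ii). Let $W_y$ be the Wasserstein distance for the cost $|s_y(\Sigma)-s_y(\Sigma')|$. The \emph{defect} of a probability measure $\sigma$ on $\overline\HH$ is
$$
\Delta(\sigma)=\EE\,W_y(\sigma,\sigma_*).
$$
For any $y$ as in Lemma~\ref{lem:apriori}(ii), formula \eqref{eq:cost} and Cauchy--Schwarz give
\begin{equation}\label{eq:costbound}
\EE|s_y(\Sigma)-s_y(\Sigma')|\le C\chi(\Sigma,\Sigma').
\end{equation}
For $y$ in a compact subset of $\HH$ the cost is at least $c\chi$. Therefore $cW(\sigma,\sigma_*)\le\Delta(\sigma)\le CW(\sigma,\sigma_*)$. The point of using $\Delta$ is the constant close to one in the next lemma.

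\begin{lemma}\label{lem:match}
Let $y'=E-V'+(V-E-\Sigma)^{-1}$, where $\Sigma$ has law $\sigma$ and is independent of $V,V'$. For each $\epsilon>0$ there is $\epsilon'>0$ such that $\Delta(\sigma)\le\epsilon'$ implies $\EE\,W_{y'}(\sigma,\sigma_*)\le(1+\epsilon)\Delta(\sigma)$.
\end{lemma}

\begin{proof}
We may assume $\sigma\ne\sigma_*$. Let $A(\Sigma)=\EE_{V,V'}W_{y'}(\sigma,\sigma_*)/\Delta(\sigma)$. Then $\int A\,d\sigma_*=1$ by \eqref{eq:rde}, and $A\le C$ by \eqref{eq:costbound}. The logarithm of the cost \eqref{eq:cost} has gradient at most $3/\im y'$ in $y'$. Moreover, $\Sigma\mapsto y'$ is a holomorphic self-map of $\HH$. Hence $\log A$ is $3$-Lipschitz for the hyperbolic metric. Thus the functions $A$ are uniformly bounded, and equicontinuous on compact subsets of $\HH$, as $\sigma$ varies. Since $\sigma_*(\HH)=1$, it follows that $\int A\,d(\sigma-\sigma_*)\to0$ as $W(\sigma,\sigma_*)\to0$.
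\end{proof}

\begin{lemma}\label{lem:contract}
Let $\gamma_0\in\overline\HH$ have law $\nu$, and let $\Sigma_1=\gamma_0+Z_1$ and $\Sigma_{k+1}=(V_k-E-\Sigma_k)^{-1}+Z_{k+1}$, with all inputs independent. There is $\theta<1$, independent of $\nu$, such that the law $\sigma$ of $\Sigma_h$ satisfies
$$
\Delta(\sigma)\le C(\theta/K)^h\,W(\nu,\mu).
$$
\end{lemma}

\begin{proof}
For $F:\HH\to\CC$ define $QF(\Sigma)=K\,\EE[\gamma^2F(\gamma+Z)]$, where $\gamma=(V-E-\Sigma)^{-1}$. By symmetry in $\Gamma_1,\dots,\Gamma_K$ and by \eqref{eq:rde}, for fixed $\gamma$,
\begin{equation}\label{eq:flux}
K\,\EE\,w(\gamma+Z)=\EE\,\frac{\im\sum_{j=1}^K\Gamma_j}{|V'-E-\sum_{j=1}^K\Gamma_j-\gamma|^2}=\EE\,\frac{\im\Gamma}{|1-\gamma\Gamma|^2}.
\end{equation}
Multiplying by $|\gamma|^2$ and averaging gives $K\,\EE[|\gamma|^2w(\gamma+Z)]=w(\Sigma)$. So $Q$ has norm at most one for the norm $\sup|F|/w$. We claim that $\|Q^4\|<1$.

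Let $|F|\le w$. Fix $(\Sigma,Z_1,Z_2,Z_3)\in\HH^4$ and put
$$
\gamma_1=(V_1-E-\Sigma)^{-1},\qquad\gamma_{j+1}=(V_{j+1}-E-\gamma_j-Z_j)^{-1}.
$$
Then $Q^3F(\Sigma)$ is the average over the $Z_j$ of
\begin{equation}\label{eq:three}
K^3\,\EE_{V_1,V_2,V_3}\big[(\gamma_1\gamma_2\gamma_3)^2F(\gamma_3+Z_3)\big].
\end{equation}
Let $\vartheta=\arg(\gamma_1\gamma_2)$. Up to sign, the Jacobian of $(V_1,V_2,V_3)\mapsto(1/\gamma_3,\vartheta)$ is
$$
\frac{\partial(\im\gamma_2,\vartheta)}{\partial(V_1,V_2)}=\im\gamma_2\,\big[\im(\gamma_1^2\gamma_2^2)-2\re\gamma_2\,\im(\gamma_1+\gamma_1^2\gamma_2)\big].
$$
The bracket equals $-2V_2^{-1}\im\gamma_1+O(V_2^{-2})$ as $V_2\to\infty$. So this real analytic function is non-zero almost everywhere.

Choose a closed box of positive $\rho^{\otimes3}$-measure near which the map is a diffeomorphism. On this box, the image of the measure $K^3|\gamma_1\gamma_2\gamma_3|^2w(\gamma_3+Z_3)\,\rho^{\otimes3}$ has a density $u(\gamma_3,\vartheta)$. The contribution of the box to \eqref{eq:three} is at most
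$$
\int\Big|\int u\,e^{2i\vartheta}d\vartheta\Big|\,d\gamma_3<\iint u\,d\vartheta\,d\gamma_3
$$
in absolute value. The density $u$ depends continuously in $L^1$ on $(\Sigma,Z_1,Z_2,Z_3)$, as one sees by approximating $\rho$ in $L^1$ by continuous functions. So the gain over the trivial bound is bounded below locally, hence on compact subsets of $\HH^4$. It follows that for each compact $\mathcal C\subset\HH$ there is $c>0$ with $|Q^3F|\le w-c1_{\mathcal C}$.

For any $\Sigma$, with probability at least $1/4$ we have $|V|\le C$, $|V-E-\Sigma|\ge c$, and $Z$ in a fixed compact subset of $\HH$. On this event $|\gamma|^2\ge c\jb\Sigma^{-2}\ge cw(\Sigma)$, and $\gamma+Z$ lies in a fixed compact set $\mathcal C\subset\HH$. Hence $|Q^4F|\le(1-c)w$, which proves the claim. Thus $\|Q^k\|\le C\theta^k$ with $\theta<1$.

By Kantorovich duality it suffices to test $\sigma-\sigma_*$ against real $C^1$ functions $f_1$ with $|\partial f_1|\le w$, where $\partial$ is the Wirtinger derivative. Put $f_{k+1}(\Sigma)=\EE f_k(\gamma+Z)$. Then $\partial f_{k+1}=K^{-1}Q\,\partial f_k$, so $|\partial f_h|\le C(\theta/K)^hw$. By \eqref{eq:flux} and Lemma~\ref{lem:apriori}(ii), the function $f(\gamma_0)=\EE f_h(\gamma_0+Z)$ has gradient at most $C(\theta/K)^h\jb{\gamma_0}^{-2}$. Since $\int f_1\,d(\sigma-\sigma_*)=\int f\,d(\nu-\mu)$, the lemma follows.
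\end{proof}

\section{Closing the loops}

Fix a large $n_1$. Let $\Nn_{n_1+1}$ consist of $m_{n_1+1}$ isolated vertices, each with $K$ far leads and one port. For $n\le n_1$ obtain $\Nn_n$ by joining the ports of $\Nn_{n+1}$ to the roots of $\GG_n$. We make $\Nn_n$ a network by putting a near lead at each of its $m_n$ ports. All lead values are independent with law $\mu$.

Let $\Ff_n$ be generated by the graph, the potential and the far leads of $\Nn_n$. Let $\nu_n$ be the conditional law, given $\Ff_n$, of $\gamma_a$ at a uniformly chosen near lead $a$. Put
$$
\varepsilon_n=W(\nu_n,\mu),\qquad\bar g_n=\EE[\Gg(\Nn_n)\,|\,\Ff_n].
$$

\begin{prop}\label{prop:step}
Let $\alpha=1/36$. There is an absolute constant $\kappa_1\in(0,1)$ such that the following holds for all large $n$, all $n_1\ge n$ and all $0\le X\le m_n$. If $\varepsilon_{n+1}\le m_{n+1}^{-\kappa_1}$ and $\bar g_{n+1}\ge X$, then, with conditional probability at least $1-m_n^{-\kappa_1}$ given $\Ff_{n+1}$,
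$$
\varepsilon_n\le m_n^{-\kappa_1}\qquad\text{and}\qquad\bar g_n\ge X-Cm_n(X/m_n)^{1+\alpha}-m_n^{1-\kappa_1/2}.
$$
\end{prop}

For the rest of this section all probabilities are conditional on $\Ff_{n+1}$. We write $m=m_n$, $h=h_n$, $q=q_n=m^{o(1)}$ and $N=m_{n+1}q\le2mq$. We first work with the raw layer, without conditioning or repair.

Assign an independent value with law $\mu$ to each of its $N$ half-edges. For $0\le t\le T=(N-m)/2$ let $\Nn^t$ be the network obtained by attaching the trees to $\Nn_{n+1}$, joining the first $t$ pairs, and treating the other $M_t=N-2t\ge m$ half-edges as near leads. For $t<T$ the next pair $(a,b)$ is a uniformly chosen pair of distinct near leads of $\Nn^t$. Let $\sigma_t$ be the law of $\Sigma_a$ for a uniformly chosen near lead $a$, and let $g_t=\EE\,\Gg(\Nn^t)$. Note that $(V_{x_a},\Gamma_a)$ is independent of $(\Sigma_a,J_a)$.

By \eqref{eq:rde}, the trees in $\Nn^0$ act on $\Nn_{n+1}$ like independent leads with law $\mu$. Along the path from a root to a near lead, the self-energy follows the recursion of Lemma~\ref{lem:contract} with $\nu=\nu_{n+1}$. Hence
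\begin{equation}\label{eq:start}
g_0=\bar g_{n+1},\qquad\Delta(\sigma_0)\le C\theta^hq^{-1}\varepsilon_{n+1}.
\end{equation}

\subsection{Concentration}

Call a value $\Gamma$ \emph{$\tau$-regular} if $\im\Gamma\ge\tau$ and $|\Gamma|\le1/\tau$. This fails with probability at most $C\tau^{1/9}$. For a near lead $c$ put $p_c=J_c/\jb{\xi_c}^2$ and $\mathbf x_c=(\gamma_c,p_c)$. This is a point of
$$
\mathcal X=\{(\gamma,p):\ \gamma\in\overline\HH,\ 0\le p\le\im\gamma/\jb\gamma^2\},
$$
which we equip with the metric $\chi+|p-p'|$. Let $\lambda^{\rm emp}$ be the empirical law of the $\mathbf x_c$ in $\Nn^t$, and $\lambda=\EE\lambda^{\rm emp}$.

\begin{lemma}\label{lem:conc}
\begin{enumerate}[{\rm (i)}]
\item $\EE\,W(\lambda^{\rm emp},\lambda)\le Cm^{-\kappa}$ and $\operatorname{Var}\Gg(\Nn^t)\le CN$.
\item Let $f$ be a function on $\mathcal X$ which may depend on $\Nn^t$ and on $a$. Suppose that $|f|\le C$ and that, for each $\tau\in(0,1)$, $f$ is $C\tau^{-3}$-Lipschitz on $\{\chi(\gamma,\xi_a)\ge\tau\}$. Then $\EE f(\mathbf x_b)=\EE f(\mathbf x')+O(m^{-\kappa})$, where $\mathbf x'$ has law $\lambda$ and is independent of everything else.
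\end{enumerate}
\end{lemma}

\begin{proof}
The network is a function of $O(N)$ independent variables and a uniform ordering of $N$ objects. Changing one variable or transposing two objects is a change of bounded rank, which affects boundedly many leads. By the usual Doob martingale, a quantity that changes by at most $\ell$ under such moves has variance at most $CN\ell^2$. The rank bound thus gives the claim on $\Gg$.

We have
$$
S_{cc}=\frac{\xi_c-\overline{\Gamma_c}}{\xi_c-\Gamma_c},\qquad p_c=\|\psi_c\|^2\,\frac{\jb{\Gamma_c}^2\chi(\xi_c,\Gamma_c)^2}{4\im\Gamma_c}.
$$
So for $\tau$-regular $\Gamma_c$, the point $\mathbf x_c$ is a $C\tau^{-6}$-Lipschitz function of $(S_{cc},\|\psi_c\|^2)$. Cover $\mathcal X$ by a partition of unity of mesh $\epsilon$, made of $O(\epsilon^{-3})$ functions $f_j$ with Lipschitz constant $C/\epsilon$. By the rank bound, the sum of $f_j(\mathbf x_c)$ over the $\tau$-regular leads has variance at most $CN\epsilon^{-2}\tau^{-12}$. Therefore
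$$
\EE\,W(\lambda^{\rm emp},\lambda)\le C\big(\epsilon+\tau^{1/9}+\epsilon^{-4}\tau^{-6}\sqrt N/m\big).
$$
Taking for $\epsilon$ and $\tau$ small powers of $1/m$ proves (i).

For (ii) we first show that $\lambda(\chi(\gamma,\xi)\le\tau)\le C\tau^{1/6}$ for every $\xi$. The self-energy $\Sigma_c$ is a sum of boundedly many lead values, constants from loops, and entries of the Green's function with $x_c$ deleted. These entries are taken at neighbors of $x_c$, which lie in the new layer. So $\PP(|\xi_c|>u)\le Cu^{-1/2}$ by Lemma~\ref{lem:apriori}. A chordal ball of radius $\tau$ either lies in $\{|z|>\tau^{-1/3}\}$ or has Euclidean diameter at most $C\tau^{1/3}$. As $\xi_c=V_{x_c}-E-\Sigma_c$ and $\chi(\gamma_c,\xi)=\chi(\xi_c,1/\xi)$, the bound follows.

The average of $f(\mathbf x_b)$ over $b$ is $\int f\,d\lambda^{\rm emp}+O(1/m)$. Extend $f$ from $\{\chi(\gamma,\xi_a)\ge\tau\}$ to a bounded $C\tau^{-3}$-Lipschitz function on $\mathcal X$. The $\lambda^{\rm emp}$-measure of the remaining set is at most $C\tau^{1/6}+W(\lambda^{\rm emp},\lambda)/\tau$. Hence
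$$
\Big|\int f\,d(\lambda^{\rm emp}-\lambda)\Big|\le C\tau^{-3}W(\lambda^{\rm emp},\lambda)+C\tau^{1/6},
$$
and (ii) follows from (i).
\end{proof}

\subsection{Closing one edge}

We use two kinds of observables of a matrix $Y$ indexed by a set of leads.
\begin{enumerate}[(A)]
\item $\Phi(Y)=\sum_c\phi_{y_c}(Y_{cc})$, summed over the near leads in the index set. Here $(\phi_y)_y$ is a measurable family of real functions on $\CC$ with $\phi_y(0)=0$, $|\nabla\phi_y|\le1$ and $\|\nabla^2\phi_y\|\le R$, where $R\ge1$.
\item $\Phi(Y)=-\|Y_{\rm far}\|_2^2$, where $Y_{\rm far}$ is the block on the far leads. Here we put $R=1$.
\end{enumerate}
On contractions these are Lipschitz in trace norm, with constants $1$ and $2$ respectively. Let $S$ and $S'$ be the scattering matrices of $\Nn^t$ and $\Nn^{t+1}$, and let $S^\circ$ be the block of $S$ on the leads other than $a,b$. Put
$$
f_a(\zeta)=\Phi(S^{a,\zeta})-\Phi(S^{a,\Gamma_a}).
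$$
Let $\Omega=0$ in case (A), and in case (B) let
$$
\Omega=\frac{8J_aJ_b}{|\xi_a\xi_b-1|^2}=\frac{8p_ap_b}{\chi(\xi_a,\gamma_b)^2}.
$$
As a function of $\mathbf x_b\in\mathcal X$ this is at most $2$, since $|\xi_a-\gamma_b|^2\ge4\im\Sigma_a\im\gamma_b$.

\begin{lemma}\label{lem:close}
$\EE\big|\Phi(S')-\Phi(S^\circ)-f_a(\gamma_b)-f_b(\gamma_a)+\Omega\big|\le CRm^{-\kappa}$.
\end{lemma}

\begin{proof}
The quantity inside is bounded by a constant, by the rank bound. We repeatedly use that
\begin{equation}\label{eq:pair}
\EE|Y_{ab}|^2\le1/(m-1)
\end{equation}
for every contraction $Y$ that depends on $\Nn^t$ but not on $(a,b)$.

Let $\bg$ and $\bg'$ be the $2\times2$ blocks at $x_a,x_b$ of the Green's functions of $\Nn^t$ and $\Nn^{t+1}$. Let $\tau=m^{-1/64}$. By Lemma~\ref{lem:apriori} and \eqref{eq:pair}, outside an event of probability $Cm^{-\kappa}$ we have
$$
x_a\ne x_b,\qquad\Gamma_a,\Gamma_b\text{ are $\tau$-regular},\qquad\|\bg'\|\le1/\tau,\qquad|S_{ab}|\le m^{-1/4}.
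$$
We assume this from now on.

Joining $a$ and $b$ adds $B=\left(\begin{smallmatrix}\Gamma_a&1\\1&\Gamma_b\end{smallmatrix}\right)$ to $G^{-1}$. Put $\mathbf T=-B(1+\bg B)^{-1}$ and $u_i=(S_{ci})_{c\ne a,b}$. The resolvent identity gives
$$
S'=S^\circ+\sum_{i,j\in\{a,b\}}\frac{\mathbf T_{ij}}{2\sqrt{-1}\,\sqrt{\im\Gamma_i\im\Gamma_j}}\;u_iu_j^\top.
$$
Since $(1+\bg B)^{-1}=1-\bg'B$, this inverse has norm at most $C\tau^{-2}$. Let $\bg^0$ be the diagonal part of $\bg$, and define $\mathbf T^0$ with $\bg^0$ in place of $\bg$. As $\|\bg-\bg^0\|\le m^{-1/4}/\tau$, we get $\|\mathbf T^0\|\le C\tau^{-3}$ and $\|\mathbf T-\mathbf T^0\|\le C\tau^{-7}m^{-1/4}$. So at the cost of an error $Cm^{-1/8}$ in $\Phi$ we may replace $S'$ by
$$
S''=S^\circ+t_{aa}u_au_a^\top+t_{bb}u_bu_b^\top+t_{ab}(u_au_b^\top+u_bu_a^\top),
$$
where the $t_{ij}$ are the above coefficients for $\mathbf T^0$, and $|t_{ij}|\le C\tau^{-4}$. They can be read off from
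$$
\bg^0+\bg^0\mathbf T^0\bg^0=\begin{pmatrix}\xi_a&1\\1&\xi_b\end{pmatrix}^{-1}.
$$
The upper left entry is $(\xi_a-\gamma_b)^{-1}$. Therefore $S^\circ+t_{aa}u_au_a^\top$ is exactly the block of $S^{a,\gamma_b}$ without the lead $b$. The omitted diagonal entry differs from $S_{bb}$ by $t_{aa}S_{ab}^2$. Thus
$$
f_a(\gamma_b)=\Phi(S^\circ+t_{aa}u_au_a^\top)-\Phi(S^\circ)+O(\tau^{-4}m^{-1/2}),
$$
and likewise for $f_b(\gamma_a)$. The off-diagonal entry and \eqref{eq:cond} give
\begin{equation}\label{eq:ohm}
2|t_{ab}|^2\|\psi_a\|^2\|\psi_b\|^2=8J_aJ_b/|\xi_a\xi_b-1|^2.
\end{equation}
It remains to evaluate the mixed difference
$$
I=\Phi(S'')-\Phi(S^\circ+t_{aa}u_au_a^\top)-\Phi(S^\circ+t_{bb}u_bu_b^\top)+\Phi(S^\circ).
$$

In case (A), write the derivative of $\phi_{y_c}$ at $S_{cc}$ as $z\mapsto\re(e_cz)$, so that $|e_c|\le1$, and let $e_c=0$ for far leads. Taylor's formula yields
$$
|I|\le C\tau^{-4}\Big|\sum_{c\ne a,b}e_cS_{ca}S_{cb}\Big|+CR\tau^{-8}\sum_c\big(|S_{ca}|^3|S_{cb}|+|S_{ca}||S_{cb}|^3\big).
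$$
The first sum is $(S\diag(e)S)_{ab}+O(|S_{ab}|)$, and \eqref{eq:pair} applies. For the second, use that the average of $|S_{cb}|$ over $b$ is at most $(m-1)^{-1/2}$ for each $c$, and that $\sum_c|S_{ca}|^3\le1$. So the contribution to the expectation is at most $CR\tau^{-8}m^{-1/2}$.

In case (B), expanding the square and using \eqref{eq:ohm} gives
$$
|I+\Omega|\le C\tau^{-8}\big(|\psi_a^*\psi_b|+|\psi_a^\top r^*\psi_b|\big).
$$
Both terms are $(a,b)$ entries of contractions, and \eqref{eq:pair} finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

Choose $\epsilon\in(0,1)$ with $\theta K^\epsilon<1$ and let $\epsilon'$ be as in Lemma~\ref{lem:match}. Suppose that $\Delta(\sigma_t)\le\epsilon'$.

By \eqref{eq:ward}, Lemma~\ref{lem:conc}(ii) applies to $f_a$. So $\EE f_a(\gamma_b)=\EE f_a(\gamma')+O(m^{-\kappa})$, where $\gamma'=(V'-E-\Sigma')^{-1}$ and $\Sigma'$ is independent with law $\sigma_t$. If $\Sigma'$ had law $\sigma_*$, then $\gamma'$ would be an independent copy of $\Gamma_a$ and $\EE f_a(\gamma')$ would vanish. Hence \eqref{eq:ward}, \eqref{eq:cost} and Lemma~\ref{lem:match} give, in case (A),
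\begin{equation}\label{eq:main}
|\EE f_a(\gamma')|\le\EE\,W_{y'}(\sigma_t,\sigma_*)\le(1+\epsilon)\Delta(\sigma_t).
\end{equation}
In case (B) the same holds with an additional factor $2$.

\smallskip
\noindent\emph{The defect.} For a family as in (A) write $\sigma[\phi]=\EE\int\phi_y\circ s_y\,d\sigma$. Let $\Delta_R(\sigma)$ be the supremum of $\sigma[\phi]-\sigma_*[\phi]$ over these families. Kantorovich duality and mollification on the scale $1/R$ give $\Delta_R\le\Delta\le\Delta_R+C/R$. Since $y_c$ is independent of $\Sigma_c$,
$$
\EE\Phi(S')=M_{t+1}\,\sigma_{t+1}[\phi],\qquad\EE\Phi(S^\circ)=M_{t+1}\,\sigma_t[\phi].
$$
Take $R=m^{\kappa/2}$ and then decrease $\kappa$. Lemma~\ref{lem:close} and \eqref{eq:main} yield
$$
\Delta_R(\sigma_{t+1})\le\Delta_R(\sigma_t)+\frac{2(1+\epsilon)}{M_{t+1}}\big(\Delta_R(\sigma_t)+Cm^{-\kappa}\big).
$$
The product of the factors $1+2(1+\epsilon)/M_{t+1}$ is at most $C(N/m)^{1+\epsilon}\le Cq^{1+\epsilon}$. With \eqref{eq:start} we obtain
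\begin{equation}\label{eq:defect}
\Delta(\sigma_t)\le C(\theta K^\epsilon)^h\,\varepsilon_{n+1}+Cq^2m^{-\kappa}.
\end{equation}
For large $n$ the right hand side is less than $\epsilon'$. So by induction \eqref{eq:defect} holds for all $t\le T$.

\smallskip
\noindent\emph{The conductance.} Lemma~\ref{lem:close} and \eqref{eq:main} in case (B) give
$$
g_{t+1}\ge g_t-\EE\Omega-C\Delta(\sigma_t)-Cm^{-\kappa}.
$$
By Lemma~\ref{lem:conc}(ii) we may replace $(V_{x_b},\Sigma_b,J_b)$ in $\EE\Omega$ by an independent copy $(V',\Sigma',J')$, at the cost $Cm^{-\kappa}$. Averaging over $V_{x_a}$ and $V'$ with Lemma~\ref{lem:apriori}(ii) then gives
$$
\EE\Omega\le C\;\EE\frac{J_a}{\jb{\Sigma_a}^2}\;\EE\frac{J'}{\im\Sigma'}+Cm^{-\kappa},
$$
where $0/0=0$. By \eqref{eq:cond}, $g_t/M_t=4\EE[J_aw(\Sigma_a)]$, so the first expectation is at most $Cg_t/M_t$. For $\beta>0$, the second is at most
$$
\frac{Cg_t}{\beta M_t}+\sigma_t\big(\im\Sigma<\beta\jb\Sigma^2\big)\le\frac C\beta\Big(\frac{g_t}{M_t}+\Delta(\sigma_t)\Big)+C\beta^{1/18}.
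$$
Here we used that $\im\Sigma/\jb\Sigma^2$ is Lipschitz for $\chi$, and Lemma~\ref{lem:apriori}(iii) for $\sigma_*$. Choosing $\beta^2=g_t/M_t+\Delta(\sigma_t)$ leads to
$$
g_{t+1}\ge g_t-C(g_t/M_t)^{1+\alpha}-C\Delta(\sigma_t)-Cm^{-\kappa}.
$$
For large $m$ the function $x\mapsto x-C(x/M_t)^{1+\alpha}$ is increasing on $[0,M_t]$. Since $g_0\ge X$, iteration gives
\begin{equation}\label{eq:gT}
g_T\ge X-Cm(X/m)^{1+\alpha}-CN\big(\max_t\Delta(\sigma_t)+m^{-\kappa}\big).
\end{equation}

\smallskip
\noindent\emph{From the raw layer to $\GG_n$.} Let $\bar\nu$ be the law of $\gamma_a$ in $\Nn^T$. By \eqref{eq:dec} and Cauchy--Schwarz, $\EE\,\chi(V-E-\Sigma,V-E-\Sigma')\le C\chi(\Sigma,\Sigma')$. Hence $W(\bar\nu,\mu)\le C\Delta(\sigma_T)$.

Conditioning on the event in Proposition~\ref{prop:repair} at most doubles the expectation of a non-negative variable. The repair has rank at most $Cq$ and affects at most $Cq$ leads. So it changes $\Gg$ by at most $Cq$. As in the proof of Lemma~\ref{lem:conc}, it moves $\lambda^{\rm emp}$ by at most $C(\tau^{-6}q/m+\tau^{1/9})$ in mean Wasserstein distance, for any $\tau\in(0,1)$. By Lemma~\ref{lem:conc}(i) and Jensen's inequality we conclude that
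$$
\EE\,W(\nu_n,\bar\nu)\le Cm^{-\kappa},\qquad\EE|\bar g_n-g_T|\le Cm^{1-\kappa}.
$$
So outside an event of probability $Cm^{-\kappa/2}$ these two quantities are at most $m^{-\kappa/2}$ and $m^{1-\kappa/2}$. With \eqref{eq:defect}, \eqref{eq:gT} and $h\to\infty$, the proposition follows for $\kappa_1=\kappa/4$. \qed

\section{Absolutely continuous spectrum}

\begin{proof}[Proof of Theorem~\ref{th:main}{\rm (i)}]
Let $d_0$ be an integer with $d_0\alpha\kappa_1>4$, and let $X_n=m_n^{1-\kappa_1/4}$. For large $n$ we have $X_{n+1}\le m_n$ and $X_{n+1}-X_n\ge X_n/n$. The loss in Proposition~\ref{prop:step} with $X=X_{n+1}$ is at most $CX_nm_n^{-\alpha\kappa_1/4}=o(X_n/n)$. So the conditions
$$
\varepsilon_n\le m_n^{-\kappa_1},\qquad\bar g_n\ge X_n
$$
pass from $n+1$ to $n$, except with probability $m_n^{-\kappa_1}$, and these probabilities are summable.

In $\Nn_{n_1+1}$ the $\gamma_a$ are independent with law $\mu$, and $\bar g_{n_1+1}$ is a sum of $m_{n_1+1}$ independent copies of a fixed positive variable. By the partition of unity argument in Lemma~\ref{lem:conc} and the law of large numbers, the conditions hold there with probability tending to one as $n_1\to\infty$. Hence for each $E\in\Dd$ and all large $n$,
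$$
\liminf_{n_1\to\infty}\EE\,\Gg(\Nn_n)\ge1/2.
$$

Fix such an $n$. Let $G^\circ$ and $\Gg^\circ$ refer to $\Nn_n$ with all near lead values replaced by $i$. In terms of blocks indexed by far and near leads, the resolvent identity reads
$$
G_{\rm far,near}=G^\circ_{\rm far,near}\big(1+\diag(\Gamma_a-i)\,G_{\rm near,near}\big),
$$
and $\|G_{\rm near,near}\|\le1/\min_a\im\Gamma_a$. So $\Gg\le C_\tau\Gg^\circ$ if all near values are $\tau$-regular. As $\Gg\le m_n$, choosing $\tau$ small gives
\begin{equation}\label{eq:pos}
\liminf_{n_1\to\infty}\EE\,\Gg^\circ>0.
\end{equation}

Now consider the Anderson model on $\GG_n\cup\dots\cup\GG_{n_1}$ with an independent copy of $\TT$ attached to each root of $\GG_{n_1}$. Let $\Xi_{n_1}(z)$ be the matrix of its Green's function at the ports of $\GG_n$, and put
$$
\mathcal R_{n_1}(z)=(1+i\Xi_{n_1}(z))(1-i\Xi_{n_1}(z))^{-1}.
$$
This is a contraction-valued holomorphic function on $\HH$. Eliminating the attached trees by a Schur complement produces the far leads. So for almost every $E\in\Dd$ the boundary value $\mathcal R_{n_1}(E)$ is the near block of the scattering matrix belonging to $G^\circ$. In particular $\Gg^\circ=m_n-\|\mathcal R_{n_1}(E)\|_2^2$.

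Finitely supported functions form a core. Hence $\mathcal R_{n_1}(z)$ converges, as $n_1\to\infty$, to the corresponding function $\mathcal R(z)$ of the restriction $H_n$ of $H$ to $\bigcup_{k\ge n}\GG_k$. The boundary values then converge weakly-$*$ in $L^\infty(\RR)$. By weak lower semicontinuity and Fatou's lemma,
$$
\int_I\EE\|\mathcal R(E)\|_2^2\,dE\le\liminf_{n_1\to\infty}\int_I\EE\|\mathcal R_{n_1}(E)\|_2^2\,dE
$$
for each bounded Borel set $I$. The set $\Dd$ is a countable union of sets on which \eqref{eq:pos} holds uniformly, with a common $n$. So for almost every $E\in\Dd$ there is $n$ such that $\mathcal R(E)$ is not unitary with positive probability. In that case the Green's function of $H_n$ has non-zero imaginary part at some port.

Up to a finite dimensional summand, $H$ and $H_n$ differ by finite rank. So their absolutely continuous spectra have the same essential support. By Kolmogorov's zero-one law for the independent layers and their potentials, this support is almost surely a non-random set, up to null sets. By the above it contains almost all of $\Dd$.

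Finally, fix a typical $\GG$. Jak\v si\'c and Last \cite{JL} proved that, for independent potentials with absolutely continuous laws, the spectral measures of $\delta_x$ and $\delta_{x'}$ are almost surely equivalent, provided their cyclic subspaces are not orthogonal. This condition holds on a connected graph. Hence almost surely $\im G(x,x;E+i0)>0$ for all $x$ and almost every $E\in\Dd$. The singular part of the spectral measure of $\delta_x$ is carried by the set where $\im\,G(x,x;E+i0)^{-1}=0$. This set does not depend on $V_x$ and meets $\Dd$ in a null set. So spectral averaging excludes singular spectrum in $\Dd$; see \cite{SW} and \cite[Proposition~2.2]{AW}.
\end{proof}

\section{Pure point spectrum}

Let $E\in\Ll$ and fix $s$ with $\varphi(s;E)<-\log K$. Then $\psi=G_\TT(\cdot,0;E+i0)$ is almost surely in $\ell^s\subset\ell^2$ and solves $(H-E)\psi=\delta_0$. So $\Gamma=\langle(H-E)\psi,\psi\rangle$ is real.

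We use the self-avoiding walk expansion. The usual finite volume criteria lose a factor of the size of the boundary, which we cannot afford. Instead we replace the weight of a walk by a quantity that is stable under perturbations of small rank.

\subsection{Regularized determinants}

For $0<\eta<1$ and a real symmetric $N\times N$ matrix $Y$ let
$$
F(Y)=\big|\det\big((Y-i\eta)^{-1}+i\eta\big)\big|^s.
$$
The matrix inside has imaginary part at least $\eta$. Therefore
\begin{equation}\label{eq:F}
\begin{aligned}
|\log F(Y)-\log F(Y')|&\le\eta^{-1}\big\|(Y-i\eta)^{-1}-(Y'-i\eta)^{-1}\big\|_1\\
&\le\min\big(2\eta^{-2}\rank(Y-Y'),\ \eta^{-3}\|Y-Y'\|_1\big).
\end{aligned}
\end{equation}
Let $Y_N$ be the Schur complement of $H-E$ on a path of $N$ vertices from the root of $\TT$ to $x$. It is tridiagonal with off-diagonal entries $1$. Its $k$-th diagonal entry is $V_k-E$ minus $K-1$ independent copies of $\Gamma$ (or $K$ copies if $k=N$), which we call \emph{side values}. One has $|G_\TT(0,x;E+i0)|=|\det Y_N|^{-1}$.

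\begin{lemma}\label{lem:reg}
There is $\omega=\omega(\eta)$, tending to $0$ with $\eta$, such that:
\begin{enumerate}[{\rm (i)}]
\item $\EE|\det Y|^{-s}\le e^{\omega N}\EE F(Y)$ for $Y=Y_0+\diag(V_1,\dots,V_N)$ with any fixed real symmetric $Y_0$;
\item $\EE F(Y_N)\le e^{\omega N}\EE|\det Y_N|^{-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $|V-\beta|\ge\sqrt\eta$ we have $|V-\beta-i\eta|\le(1+\sqrt\eta)|V-\beta|$. The remaining values of $V$ contribute at most $C\eta^{(1-s)/2}\jb\beta^{-2}$ to $\EE|V-\beta|^{-s}$. By \eqref{eq:dec},
$$
\EE|V-\beta|^{-s}\le e^\omega\,\EE|V-\beta-i\eta|^{-s}
$$
uniformly in $\beta\in\CC$. A determinant is affine in each diagonal entry. Applying this bound to one entry at a time gives $\EE|\det Y|^{-s}\le e^{\omega N}\EE|\det(Y-i\eta)|^{-s}$. As the eigenvalues of $(Y-i\eta)^{-1}$ lie in $\HH$, we have $|\det(Y-i\eta)|^{-s}\le F(Y)$. This proves (i).

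For (ii), let $D_k$ be the diagonal entries of $Y_N$. By Hadamard's inequality,
$$
F(Y_N)=\frac{|\det(1+\eta^2+i\eta Y_N)|^s}{|\det(Y_N-i\eta)|^s}\le|\det Y_N|^{-s}\prod_k(1+3\eta+\eta|D_k|)^s.
$$
By \eqref{eq:rde}, $\Gamma$ has a density bounded by $C/x^2$. So the independent variables $D_k$ have densities bounded by $C\jb x^{-2}$. Splitting at $|D_k-\beta|=\jb\beta/2$ shows that
$$
\EE\big[|D_k|^s|D_k-\beta|^{-s}\big]\le C\jb\beta^{-s}\le C\,\EE|D_k-\beta|^{-s}.
$$
So the factors of the product can be removed one at a time, each at the cost $1+C\eta^s$.
\end{proof}

By Lemma~\ref{lem:reg}(ii) we can fix $\eta$ and $\vartheta<1$ such that
\begin{equation}\label{eq:decay}
e^{\omega N}\,\EE F(Y_N)\le C(\vartheta^2/K)^N\qquad\text{for all }N.
\end{equation}
From now on constants may depend on $\eta$. Suppose $Y'$ arises from $Y_N$ by replacing each side value $\Gamma_j$ by a real $\Gamma_j'$. Let $U_j\in[0,1]$, and let the triples $(\Gamma_j,\Gamma_j',U_j)$ be independent of each other and of the $V_k$. Then for each constant $C_0$,
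\begin{equation}\label{eq:replace}
\EE\big[F(Y')\,e^{C_0\sum_jU_j}\big]\le\exp\Big(C\sum_j\EE\big[U_j+\min(1,|\Gamma_j-\Gamma_j'|)\big]\Big)\,\EE F(Y_N).
\end{equation}
Indeed, by \eqref{eq:F} the $j$-th replacement costs a factor $1+C(U_j+\min(1,|\Gamma_j-\Gamma'_j|))$. This factor can be averaged separately, because $F$ varies only by a bounded factor as $\Gamma_j$ varies.

\begin{lemma}\label{lem:finite}
Let $G_L$ be the Green's function of $H$ on $\TT_L$ at energy $E$. Put $\Gamma^L=G_L(0,0)$ and $b_L=\sum_u|G_L(0,u)|$, summed over the last generation. For almost every $E\in\Ll$,
$$
\liminf_{L\to\infty}\EE\big[\min(1,|\Gamma^L-\Gamma|)+\min(1,b_L)\big]=0.
$$
\end{lemma}

\begin{proof}
Let $e_L(E)=\EE\min(1,|\Gamma^L-\Gamma|)$ and let $I\subset\Ll$ be bounded. As in the previous section, the Cayley transforms of $\Gamma^L$ converge weakly in $L^2(I)$ to that of $\Gamma$. All of them have modulus one on $I$, so the convergence is strong. Hence $\int_Ie_L\,dE\to0$. Along a subsequence, both $e_L$ and $L^{-1}\sum_{j<L}e_j$ then tend to zero for almost every $E\in I$.

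We have $|G_L(0,u)|=|\det Y'|^{-1}$, where $Y'$ has side values of the form $\Gamma^j$, $j<L$, and side values $0$ at the last vertex. Lemma~\ref{lem:reg}(i), \eqref{eq:replace} and \eqref{eq:decay} give $\EE\,b_L^s\le C\vartheta^{2L}\exp(C\sum_{j<L}e_j)$. This tends to zero along the subsequence.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}(ii)}

Fix any realization of $\GG$, a vertex $o$, and $E$ as in Lemma~\ref{lem:finite}. Let $x\in\GG_n$ with $n$ large, and let $N=\lceil A\log n\rceil$, with a constant $A$ to be chosen. Let $\Lambda$ be a finite set containing $o$ and the ball of radius $2N$ around $x$. For a self-avoiding path $\pi=(\pi_1,\dots,\pi_N)$ starting at $x$, let $Y_\pi$ be the Schur complement of $H_\Lambda-E$ on $\pi$. We claim that, uniformly in $\pi$ and $\Lambda$,
\begin{equation}\label{eq:path}
\EE F(Y_\pi)\le e^{o(N)}\vartheta^{-N}\,\EE F(Y_N).
\end{equation}

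Let $L$ be a constant, to be chosen by Lemma~\ref{lem:finite}. Call an index $k$ \emph{bad} if $k\in\{1,N\}$, or if there is $k'$ with $|k-k'|>2L+2$ and $\operatorname{dist}(\pi_k,\pi_{k'})\le2L+2$. By Proposition~\ref{prop:geom}, there is no cycle of length less than $\ell=h_n/4$ within distance $2N$ of $x$. Cut $\pi$ into $O(N/\ell)$ segments of length at most $\ell/8$.

A pair $(k,k')$ as above has $|k-k'|>\ell/2$, so it lies in two different segments. Suppose $(j,j')$ is another such pair in the same two segments. The two connecting paths and the pieces of the segments between them have total length less than $\ell$, so they form a tree. Both connecting paths must contain the unique path between the two pieces in this tree, whence $|k-j|\le4L+4$. So the number of bad indices is $O(L(N/\ell)^2)=o(N)$.

If $k$ is not bad, then $\pi_k$ has $K-1$ neighbors $z$ off the path. Each is the root of a copy $B_z$ of $\TT_L$ pointing away from $\pi_k$. Let $\partial_z$ be the next generation. All sets $B_z\cup\partial_z$ are disjoint from each other and from $\pi$, since an intersection would make $k$ bad or create a short cycle.

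Condition on the potential in the sets $B_z$ and eliminate them by Schur complements. Eliminating $B_z$ subtracts a copy $\Gamma^L_z$ of $\Gamma^L$ from the diagonal entry at $\pi_k$ and alters the block on $\partial_z$. It also creates real couplings $\beta_z(p)$ between $\pi_k$ and the sites $p\in\partial_z$. The sum $\|\beta_z\|=\sum_p|\beta_z(p)|$ is $K$ times the corresponding copy of $b_L$.

We switch these couplings off for one $z$ at a time, replacing $\beta_z$ by $t\beta_z$ with $0\le t\le1$. Let $G^\eta$ be the Green's function of the current matrix with $-i\eta$ added on $\pi$. Its block on $\pi$ is $(Y_\pi-i\eta)^{-1}$, and $\eta\|1_\pi G^\eta\delta_p\|^2=\im G^\eta(p,p)$. So \eqref{eq:F} gives
$$
|\partial_t\log F|\le2\eta^{-5/2}\sum_{p\in\partial_z}|\beta_z(p)|\,\big(\im G^\eta(p,p)\big)^{1/2}.
$$
As a function of $V_p$, $F$ varies by a bounded factor, and $\EE_{V_p}\im G^\eta(p,p)\le C$. Thus the conditional expectation satisfies $|\partial_t\EE F|\le C\|\beta_z\|\,\EE F$. Moreover, the whole change of $Y_\pi$ has rank at most two. So switching off $\beta_z$ costs at most a factor $\exp(C\min(1,\|\beta_z\|))$.

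Afterwards, outside the bad rows and columns, the Schur complement on $\pi$ agrees with a tridiagonal matrix $Y'$ whose side values are the $\Gamma^L_z$. At bad indices we give $Y'$ fresh independent copies of $\Gamma$. By \eqref{eq:F} the bad indices cost a factor $e^{o(N)}$. Now apply \eqref{eq:replace} with $U_z=\min(1,\|\beta_z\|)$. The constants do not depend on $L$, so Lemma~\ref{lem:finite} provides an $L$ for which the exponential in \eqref{eq:replace} is at most $\vartheta^{-N}$. This proves \eqref{eq:path}.

Iterating the identity $G_\Lambda(x,o)=-G_\Lambda(x,x)\sum_{x'\sim x}G_{\Lambda\setminus\{x\}}(x',o)$ gives
$$
G_\Lambda(x,o)=(-1)^N\sum_\pi\frac1{\det Y_\pi}\sum_{x'\sim\pi_N,\;x'\notin\pi}G_{\Lambda\setminus\pi}(x',o),
$$
a sum of at most $2K^N$ terms. Take the $s$-th moment of each term. The last factor does not depend on the potential on $\pi$, so Lemma~\ref{lem:reg}(i) replaces $|\det Y_\pi|^{-s}$ by $e^{\omega N}F(Y_\pi)$. Next average over $V_{x'}$ and $V_o$. These change $F$ by a bounded factor, and Lemma~\ref{lem:apriori}(i) bounds the last factor. With \eqref{eq:path} and \eqref{eq:decay} we obtain
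$$
\EE|G_\Lambda(x,o)|^s\le Ce^{o(N)}\vartheta^N\le n^{-d-3}
$$
for large $n$, if $A$ is large enough.

Since $\#\GG_n\le Cn^{d+1}$, these bounds are summable over $x$, and the finitely many remaining $x$ are covered by Lemma~\ref{lem:apriori}(i). Let $\psi_j$ be the restriction of $G_\Lambda(\cdot,o)$ to the ball of radius $j$ around $o$, where $\Lambda$ is the ball of radius $2j$. Then $\sup_j\EE\|\psi_j\|^s<\infty$ for the $\ell^2$ norm. By Fatou's lemma, almost surely a subsequence converges weakly in $\ell^2$. Its limit solves $(H-E)\psi=\delta_o$.

Hence the spectral measure $\mu_o$ of $\delta_o$ almost surely satisfies $\int(t-E)^{-2}d\mu_o(t)<\infty$ for almost every $E\in\Ll$. By the Simon--Wolff criterion \cite{SW}, this implies that $\mu_o$ is almost surely pure point on $\Ll$. As $o$ was arbitrary, the proof is complete. \qed

\end{document}
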